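\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{booktabs,enumitem}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\Ent}{\mathcal E}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

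\title{Balanced Feistel networks reach the counting bound\\ up to a logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $N=2^n$, and consider the balanced Feistel network on $2n$-bit blocks with
$r$ independent uniformly random round functions. We prove that $q\le N^2$
adaptive encryption and decryption queries distinguish it from a uniformly
random even permutation with advantage at most $\varepsilon$, provided that
\[
 r\ge C\,(n+q/N)\bigl(n+\log_2(1/\varepsilon)\bigr).
\]
Counting keys shows that about $2q/N$ rounds are necessary. Earlier security
proofs stop at $q=N$, whatever the number of rounds. In particular,
$O(N\log N)$ rounds randomize the entire codebook, against a lower bound of
$(2-o(1))N$. We view the blocks as cards on an $N\times N$ grid whose columns
and rows are shifted alternately. The proof has four ingredients. First, a
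symmetry of the round functions couples the configuration to a twin with the
same law. Second, exposing the two copies one card at a time gives two lower
bounds for the entropy lost in a round. Third, a row round and a column round
together contract the relative entropy of $K$ marked cards at rate $N/K$,
which is the optimal order. Finally, truncation and a dimension argument pass
from seven eighths of the cards to all of them. Apart from standard facts, the
only result quoted without proof is an estimate of Liebeck and Shalev on the
character degrees of symmetric groups.
\end{abstract}

\tableofcontents

\section{Introduction and historical context}\label{sec:intro}

Let $G=\mathbb F_2^n$ and $N=2^n$. The Feistel round with round function
$f:G\to G$ is the permutation
\[
 \Phi_f(L,R)=(R,\,L+f(R))
\]
of $\Omega=G\times G$. The $r$-round balanced Feistel network is
$\Psi_r=\Phi_{f_r}\circ\cdots\circ\Phi_{f_1}$, where the $f_i$ are independent
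and uniformly random. For $n\ge2$ every round is an even permutation, and the
rounds generate $\Alt(\Omega)$ \cite{EG}. Let $\Adv(r,q)$ be the largest
advantage with which a computationally unbounded adversary distinguishes
$\Psi_r$ from a uniform element of $\Alt(\Omega)$, using $q$ adaptive queries
to the permutation or its inverse. For $q\le N^2-2$, one may replace
$\Alt(\Omega)$ by $\Sym(\Omega)$ without changing this number. For $q=N^2$, it
is the total-variation distance of $\Psi_r$ from the uniform law on
$\Alt(\Omega)$.

Luby and Rackoff proved that four rounds are secure for $q\ll N^{1/2}$
\cite{LR}. Maurer and Pietrzak \cite{MP} and Patarin \cite{P03} raised the
exponent from $1/2$ to any number below one by using more rounds. Patarin then
treated the range $q\ll N$ with six rounds \cite{P04}; see \cite{CDNPS} for
later work on the counting estimates in that approach. Hoang and Rogaway gave
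a coupling proof that also covers generalized networks \cite{HR}.

All these bounds become vacuous by $q=N$, however large $r$ is. For fixed $r$
the order $N$ cannot be improved, but the attack responsible for this uses
about $rN/2$ queries. This leaves a natural problem in the range
$N<q\le N^2$: do further rounds buy further queries, at close to the rate that
counting permits? The range matters for encryption on small domains, where an
adversary may see much of the codebook. The lack of a guarantee for balanced
Feistel networks was one reason for building ciphers from card shuffles
instead \cite{MRS,HMR,RY}. To our knowledge, Theorem~\ref{thm:main} is the
first security bound in this range with a nearly optimal number of rounds.
Table~\ref{tab:history} places it among the earlier results.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Work & rounds & queries tolerated \\
\midrule
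Luby--Rackoff \cite{LR} & $4$ & $q\ll N^{1/2}$ \\
Maurer--Pietrzak \cite{MP} & $O_\delta(1)$ & $q\le N^{1-\delta}$ \\
Patarin \cite{P03} & $10$ & $q\ll N^{1-\delta}$ \\
Patarin \cite{P04} & $6$ & $q\ll N$ \\
Hoang--Rogaway \cite{HR} & $O_\delta(1)$ & $q\le N^{1-\delta}$, also for generalized networks \\
This paper & $O(n^2+nq/N)$ & every $q\le N^2$ \\
\bottomrule
\end{tabular}
\caption{Security against adaptive queries in both directions.}
\label{tab:history}
\end{table}

The counting bound is easy to state. Query $q$ fixed blocks. The network has
at most $N^{Nr}$ possible lists of answers. The ideal list is uniform on a set
of size at least $\frac12(N^2)_q\ge\frac12(N^2/e)^q$, where $(m)_q$ denotes
the falling factorial. Therefore $\Adv(r,q)\le1/2$ forces
\begin{equation}\label{eq:lower}
 r\ge\left(2-\frac{\log_2e}{n}\right)\frac qN-\frac2{nN}.
\end{equation}

\subsection{Main theorem}

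\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $C,n_0$ such that, for $n\ge n_0$,
$1\le q\le N^2$ and $0<\varepsilon<1$,
\begin{equation}\label{eq:main}
 r\ge C\left(n+\frac qN\right)\left(n+\log_2\frac1\varepsilon\right)
 \qquad\Longrightarrow\qquad \Adv(r,q)\le\varepsilon .
\end{equation}
In particular, after $O(N\log(N/\varepsilon))$ rounds the law of $\Psi_r$ is
within $\varepsilon$ of uniform on $\Alt(\Omega)$ in total variation.
\end{theorem}

For $q\ge nN$ and $\varepsilon\ge N^{-O(1)}$, the bounds \eqref{eq:lower} and
\eqref{eq:main} differ by a factor $O(n)$. Thus $q=N^\gamma$ queries require
$N^{\gamma-1+o(1)}$ rounds for every $1\le\gamma\le2$, and that many rounds
suffice. We do not remove the factor $n$. The entropy estimate behind the
theorem does have the optimal order; see Theorem~\ref{thm:clock}.

The plan of the proof resembles that of Jiang's work on the Thorp shuffle
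\cite{Jiang}, which builds on the entropy method of Morris \cite{Morris}.
Jiang exposes the cards in order, uses a symmetric random partner to obtain
two separate entropy losses, and converts estimates for marked cards into an
estimate for the deck by truncation and representation dimensions. We use
a different partner. Ours is a second copy of the whole
configuration, rather than a second card. Its construction and analysis, in
Appendices~\ref{app:twin} and~\ref{app:losses}, are the new part of the paper.

A Fourier transfer from partial permutations to the full deck is also a step
in OpenAI's optimal-order bound for the Thorp shuffle \cite{OAI}.
Section~\ref{sec:amplify} is a version of that step, and we claim no novelty
for it. Shang \cite{Shang} recently determined the order of the mixing time of
the torus shuffle, which moves cards along the lines of a square grid, one
line by one unit at a time.

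\subsection{From the Feistel network to the square grid, step by step}
\label{subsec:grid}

\paragraph{Rows and columns.}
Regard $(x,y)\in\Omega$ as the point in row $x$ and column $y$ of a grid.
For $g:G\to G$ define the \emph{column shift} and the \emph{row shift}
\[
 C_g(x,y)=(x+g(y),\,y),\qquad R_g(x,y)=(x,\,y+g(x)).
\]
Both are involutions. Direct substitution gives
$\Phi_{f_2}\circ\Phi_{f_1}=R_{f_2}\circ C_{f_1}$. An even number of Feistel
rounds is therefore an alternating product of independent uniform column and
row shifts. From now on, odd-numbered rounds are column rounds and
even-numbered rounds are row rounds. Transposing the grid exchanges the two
kinds. In particular, for even $t$ the inverse of $\Psi_t$ has the law of
$\Psi_t$ conjugated by the transposition of the grid.

\paragraph{A symmetry of the law.}
The row shifts form a group, and a row round applies a uniform element of it.
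After a row round, one more fixed row shift $s$ therefore leaves the law of
the configuration unchanged. If we insert $s$ and then apply the next column
round $C_g$, we obtain a \emph{twin} of the true configuration. The two have
the same law, and they differ by the permutation $w=C_g\,s\,C_g$.

\paragraph{A sixteen-point example.}
Take $n=2$, and let $s$ add $01$ to $y$ in row $00$ only. Then $w$ consists of
the two transpositions
\[
 (g(00),00)\leftrightarrow(g(01),01),\qquad
 (g(10),10)\leftrightarrow(g(11),11).
\]
The four values of $g$ are independent and uniform. So $w$ performs one
uniform transposition between the first two columns and an independent one
between the last two.

\paragraph{What the example shows.}
For general $n$, shifting one row gives $N/2$ independent transpositions in
the same way. A Feistel round moves whole lines rigidly, but a configuration
and its twin differ by many independent moves of single cards. We use those
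moves to measure the entropy that the round removes.

\section{Notation and elementary facts}\label{sec:notation}

Put $M=N^2$. Logarithms without a base are natural, and
$\log^+x=\max\{\log x,0\}$. The letters $c,C$ denote positive absolute
constants that may change from line to line. We assume throughout that $n$
exceeds a suitable absolute constant.

Let $\Omega_K$ be the set of ordered $K$-tuples of distinct points of
$\Omega$. We call $X=(X_1,\dots,X_K)\in\Omega_K$ a configuration of $K$
\emph{cards}, and write $X_{<i}=(X_1,\dots,X_{i-1})$. Permutations of $\Omega$
act on it coordinatewise. Let $D(P\Vert P')$ be relative entropy, and let
$\Ent(X)$ be the relative entropy of the law of $X$ with respect to the
uniform law on $\Omega_K$.

For a random configuration $X$, let $p_i$ be the conditional law of $X_i$
given $X_{<i}$. It is supported on the set $F_i$ of points not occupied by
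$X_{<i}$. Writing $u_F$ for the uniform law on $F$, the chain rule reads
\begin{equation}\label{eq:chain}
 \Ent(X)=\sum_{i=1}^K\E\,D(p_i\Vert u_{F_i}).
\end{equation}
We also use data processing, Pinsker's inequality, and the variational
inequality
\begin{equation}\label{eq:variational}
 D(P\Vert P')\ge\E_P\varphi-\log\E_{P'}e^\varphi
 \ge\E_P\varphi+1-\E_{P'}e^\varphi .
\end{equation}
Here $\varphi$ may equal $-\infty$ on a $P$-null set.

Except in Sections~\ref{sec:amplify}--\ref{sec:limits}, the number of cards
satisfies
\begin{equation}\label{eq:range}
 100nN\le K\le 7M/8 .
\end{equation}
In particular $|F_i|\ge M/8$. Let $X^{(t)}$ be the configuration after $t$
rounds, started from an arbitrary law on $\Omega_K$ that is independent of
the round functions. Let $p_i^{(t)}$ be its conditional laws, and put
\[
 \Ent_t=\Ent(X^{(t)}),\qquad \Delta_t=\Ent_{t-1}-\Ent_t\ge0 .
\]

\subsection{A short dictionary}

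\begin{center}
\begin{tabular}{p{0.2\textwidth}p{0.72\textwidth}}
\toprule
Object & Role \\
\midrule
Card & One queried block, followed through the rounds. \\
$\Delta_t$ & The relative entropy removed by round $t$. \\
Twin & The configuration obtained by inserting an extra shift before the latest round. \\
$\rho$ & The probability that a given card differs from its twin; it has order $N/K$. \\
Quiet pair & Two columns in which no exposed card differs from its twin. \\
Regular part & A law on permutations conditioned so that eight marginal densities are bounded. \\
\bottomrule
\end{tabular}
\end{center}

\subsection{Two external inputs}

\begin{enumerate}[label=(E\arabic*)]
\item \textbf{Chernoff--Hoeffding bounds} \cite{Hoeffding}. If $Z$ is a sum of
$m$ independent Bernoulli variables and $\mu=\E Z$, then
\[
 \Prb(Z\ge2\mu)\le e^{-\mu/3},\qquad
 \Prb(Z\le\mu/2)\le e^{-\mu/8},\qquad
 \Prb(Z\ge\mu+v)\le e^{-2v^2/m}\quad(v>0).
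\]
\item \textbf{Character degrees} \cite[Theorem 1.1]{LS}. Let $d_\lambda$ be
the dimension of the irreducible representation $\lambda$ of $S_m$. For each
fixed $\alpha>0$,
\[
 \sum_\lambda d_\lambda^{-\alpha}=2+O(m^{-\alpha})\qquad(m\to\infty).
\]
The term $2$ comes from the trivial and sign representations.
\end{enumerate}

\section{Overview of the proof}\label{sec:overview}

\subsection*{The central difficulty}
Coupling proofs such as \cite{HR} reveal the trajectories of the earlier
cards and wait for the next card to read an unused entry of a round function.
Once there are many more than $N$ earlier cards, they typically use every
entry of every round function. The next trajectory is then determined. We
need a source of randomness that is still available after $K\gg N$ cards have
been exposed.

\begin{center}
\begin{tabular}{p{0.3\textwidth}p{0.25\textwidth}p{0.35\textwidth}}
\toprule
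Question & Tool & Result \\
\midrule
What remains random after many cards are exposed? & The twin & A fresh move of the next card, with probability of order $N/K$ \\
How much entropy does that move remove? & Two test functions & A square-root loss and a logarithmic loss \\
How are both coordinates controlled? & Two consecutive rounds & Entropy contraction at rate $N/K$ \\
How are the last cards handled? & Truncation and dimensions & Mixing on $\Alt(\Omega)$ \\
\bottomrule
\end{tabular}
\end{center}

\paragraph{1. The twin.}
Insert a shift on a fraction $\rho\asymp N/K$ of the rows. The configuration
and its twin each have relative entropy $\Ent_t$. By data processing, their
joint relative entropy with respect to the stationary coupling is at most
$\Ent_{t-1}$. Any excess of the joint entropy over $\Ent_t$ is therefore a
lower bound for $\Delta_t$.

\paragraph{2. Two entropy losses.}
Expose both copies card by card. A pair of columns contains a moved card with
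probability bounded away from one, so many pairs stay quiet until the end. In
the stationary coupling, the next card in a quiet pair moves to a nearly
uniform point of the other column with probability of order $\rho$. One test
function turns this into a square-root measure of nonuniformity. A second
detects concentration within a column.

\paragraph{3. The clock.}
The second loss does not see concentration on a few columns. The preceding
row round does see it, because a column round leaves every card in its
column. Combining the two rounds gives
$\Delta_{t-1}+\Delta_t\ge c\rho\,\Ent_t$, up to a negligible error.

\paragraph{4. From marked cards to the codebook.}
The clock applies to the complement of any eighth of the grid. After
truncation, eight such marginals have bounded densities. Every irreducible
representation decomposes into pieces that have small dimension on at least
one of the eight blocks. This makes all Fourier coefficients other than the
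trivial and sign coefficients polynomially small in their dimension, and four
convolutions finish the proof.

We next state the analytic inputs and deduce the theorem. The inputs are
proved in the appendices.

\section{Quantitative inputs used in the proof}\label{sec:inputs}

Let $p$ be a probability law on $F\subseteq\Omega$, extended by zero to
$\Omega$. Write $p^{\col}(y)$ and $p^{\row}(x)$ for its column and row masses.
Define
\begin{align}
 V(p)&=1-\frac1{|F|}\Bigl(\sum_{z\in F}\sqrt{p(z)}\Bigr)^2,\label{eq:V}\\
 \Lambda_{\col}(p)&=\sum_{x,y}p(x,y)\,
   \log^+\frac{Np(x,y)}{64\,(p^{\col}(y)+1/N)},\label{eq:Lambda}\\
 \Gamma_{\col}(p)&=\sum_yp^{\col}(y)\log^+\frac{Np^{\col}(y)}{64}.
 \label{eq:Gamma}
\end{align}
The quantity $V$ is the square-root defect used in \cite{Jiang}. The
quantity $\Lambda_{\col}$ measures concentration inside columns, and
$\Gamma_{\col}$ measures concentration on a few columns. Define
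$\Lambda_{\row}$ and $\Gamma_{\row}$ by transposition.

Let $h$ be the largest power of two not exceeding $\max\{1,M/(16K)\}$, and put
$\rho=h/N$. Under \eqref{eq:range},
\begin{equation}\label{eq:rho}
 \max\left\{\frac1N,\frac{N}{32K}\right\}\le\rho\le\frac1{32}.
\end{equation}

\begin{proposition}[Entropy loss in one round]\label{prop:loss}
If $t\ge4$ and round $t$ is a column round, then
\begin{equation}\label{eq:loss}
 \rho\sum_{i=1}^K\E\bigl[V(p_i^{(t)})+\Lambda_{\col}(p_i^{(t)})\bigr]
 \le C\bigl(\Delta_t+N^{-37}\bigr).
\end{equation}
For a row round the same holds with $\Lambda_{\row}$.
\end{proposition}

\begin{lemma}[Scalar comparisons]\label{lem:scalar}
If $|F|\ge M/8$, then every law $p$ on $F$ satisfies
\begin{align}
 p\{z:|F|p(z)\ge4\}&\le8V(p),\label{eq:tail}\\
 D(p\Vert u_F)&\le CV(p)+\Lambda_{\col}(p)+\Gamma_{\col}(p),\label{eq:split}\\
 \Gamma_{\col}(p)&\le\Lambda_{\row}(p)+32V(p).\label{eq:cross}
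\end{align}
Rows and columns may be interchanged.
\end{lemma}

Proposition~\ref{prop:loss} is proved in Appendix~\ref{app:losses}, and
Lemma~\ref{lem:scalar} in Appendix~\ref{app:scalar}.

\section{An entropy clock at the optimal rate}\label{sec:clock}

One round uses $N\log N$ nats of randomness, so
$\Ent_t\ge\Ent_0-tN\log N$. A deterministic start has $\Ent_0\asymp K\log N$.
It therefore takes at least $cK/N$ rounds to halve the relative entropy. The
next theorem matches this order.

\begin{theorem}[Entropy clock]\label{thm:clock}
Under \eqref{eq:range}, for every initial law and every $t\ge0$,
\begin{equation}\label{eq:clock}
 \Ent_t\le2e^{-ctN/K}\,\Ent_0+N^{-30}.
\end{equation}
\end{theorem}
\begin{proof}
Let $t\ge5$, and suppose that round $t$ is a column round with function $g$.
The other case is its transpose. Card $i$ has the same column at times $t-1$
and $t$. Since $g$ is independent of $X^{(t-1)}$, the law of this column given
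$(X^{(t-1)}_{<i},g)$ is the column marginal of $p_i^{(t-1)}$. The prefix
$X^{(t)}_{<i}$ is a function of $(X^{(t-1)}_{<i},g)$, and $\Gamma_{\col}$ is
convex in the column marginal. Jensen's inequality and \eqref{eq:cross} give
\[
 \E\,\Gamma_{\col}(p_i^{(t)})\le\E\,\Gamma_{\col}(p_i^{(t-1)})
 \le\E\bigl[\Lambda_{\row}(p_i^{(t-1)})+32V(p_i^{(t-1)})\bigr].
\]
Insert this and \eqref{eq:split} in \eqref{eq:chain}. Applying
Proposition~\ref{prop:loss} to rounds $t$ and $t-1$ yields
\[
 \rho\,\Ent_t\le C\bigl(\Delta_t+\Delta_{t-1}+N^{-37}\bigr)
 =C\bigl(\Ent_{t-2}-\Ent_t+N^{-37}\bigr).
\]
Thus $\Ent_t\le(\Ent_{t-2}+N^{-37})/(1+c\rho)$ for all $t\ge5$, where we may
take $c\le1$. Since $\Ent_t$ is nonincreasing, iteration gives, for $t\ge3$,
\[
 \Ent_t\le(1+c\rho)^{-\lfloor(t-3)/2\rfloor}\,\Ent_0+\frac{N^{-37}}{c\rho}.
\]
Now \eqref{eq:rho} gives \eqref{eq:clock} after decreasing $c$. For $t<3$ use
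$\Ent_t\le\Ent_0$.
\end{proof}

\begin{corollary}[Marked cards]\label{cor:marked}
There is an absolute constant $C_1$ such that, under \eqref{eq:range}, for
every even $t\ge C_1nK/N$ and every $\mathbf x\in\Omega_K$, the laws of
$\Psi_t\mathbf x$ and $\Psi_t^{-1}\mathbf x$ are within $N^{-2}$ of uniform on
$\Omega_K$ in total variation.
\end{corollary}
\begin{proof}
We have $\Ent_0\le K\log M\le N^3$. For large $C_1$, \eqref{eq:clock} gives
$\Ent_t\le2N^{-30}$, and Pinsker's inequality applies. The statement for the
inverse follows by transposing the grid, as in Section~\ref{subsec:grid}.
\end{proof}

\section{Truncation and amplification to the whole codebook}\label{sec:amplify}

This section uses no property of Feistel networks. Partition $\Omega$ into
sets $B_1,\dots,B_8$ of size $M/8$, and let $H_j=\Sym(B_j)$. The restriction
of a permutation $\sigma$ to $\Omega\setminus B_j$ determines the coset
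$\sigma H_j$, and conversely.

Densities and $L^2$ norms are taken with respect to the uniform law on the
group in question. If $f$ is a probability density on $\Sym(\Omega)$, the
density of the restriction to $\Omega\setminus B_j$ is
\[
 m_j^f(\sigma)=\E_{k\in H_j}f(\sigma k).
\]
Let $\varrho_\lambda$ be a unitary realization of the irreducible
representation $\lambda$. With
$\widehat f(\lambda)=\E_\sigma f(\sigma)\varrho_\lambda(\sigma)$, Plancherel's
formula is $\norm f_2^2=\sum_\lambda d_\lambda\lVert\widehat f(\lambda)\rVert_{\HS}^2$.

\begin{lemma}[Bounded marginals give small Fourier coefficients]\label{lem:fourier}
If $f$ is a probability density and $m_j^f\le4$ for $1\le j\le8$, then
\[
 \lVert\widehat f(\lambda)\rVert_{\HS}^2\le Cd_\lambda^{-5/8}
 \qquad\text{for every }\lambda .
\]
\end{lemma}
\begin{proof}
Let $\tau$ be an irreducible representation of $H_j$, with real character
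$\chi_\tau$. Let $\Pi_{j,\tau}$ be the orthogonal projection of the space of
$\lambda$ onto its $\tau$-isotypic part. The function
\[
 f_{j,\tau}(\sigma)=d_\tau\,\E_{k\in H_j}\chi_\tau(k)f(\sigma k)
\]
has Fourier coefficient $\widehat f(\lambda)\Pi_{j,\tau}$. On a coset
$\sigma H_j$, it is $m_j^f(\sigma)$ times an average of translates of
$d_\tau\chi_\tau$. Each translate has $L^2(H_j)$ norm $d_\tau$. Therefore
$\norm{f_{j,\tau}}_2^2\le d_\tau^2\,\E(m_j^f)^2\le4d_\tau^2$, and Plancherel's
formula gives
\begin{equation}\label{eq:isotypic}
 d_\lambda\lVert\widehat f(\lambda)\Pi_{j,\tau}\rVert_{\HS}^2\le4d_\tau^2 .
\end{equation}

The restriction of $\lambda$ to $H_1\times\cdots\times H_8$ is an orthogonal
sum of representations $\tau_1\otimes\cdots\otimes\tau_8$. Each has
$\prod_jd_{\tau_j}\le d_\lambda$, so some factor has dimension at most
$d_\lambda^{1/8}$. Each $\Pi_{j,\tau}$ acts on such a summand as zero or as
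the identity. Hence, as positive semidefinite operators,
\[
 \mathrm{Id}\le\sum_{j=1}^8\ \sum_{\tau:\,d_\tau\le d_\lambda^{1/8}}\Pi_{j,\tau}.
\]
Multiply by $\widehat f(\lambda)^*\widehat f(\lambda)$, take traces, and use
\eqref{eq:isotypic}. This gives
\[
 d_\lambda\lVert\widehat f(\lambda)\rVert_{\HS}^2
 \le32\sum_{\tau:\,d_\tau\le d_\lambda^{1/8}}d_\tau^2
 \le32\,d_\lambda^{3/8}\sum_\tau d_\tau^{-1},
\]
where $\tau$ ranges over the irreducible representations of $S_{M/8}$. The
last sum is bounded by (E2).
\end{proof}

\begin{proposition}[Four copies suffice]\label{prop:transfer}
Let $\mu$ be a law on $\Alt(\Omega)$. Suppose that, for each $j$, the
restriction to $\Omega\setminus B_j$ is within $\eta\le1/32$ of a uniform
injection in total variation. Then
\[
 \norm{\mu^{*4}-u_{\Alt(\Omega)}}_{\TV}\le64\eta+CM^{-3/4}.
\]
\end{proposition}
\begin{proof}
Let $m_j$ be the $j$th marginal density of $\mu$. Since $m_j\le2(m_j-1)$ on
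$\{m_j>2\}$, this set has $\mu$-probability at most $2\eta$. Let $\nu$ be
$\mu$ conditioned on the event that $m_j\le2$ for all $j$. Then
$\norm{\mu-\nu}_{\TV}\le16\eta\le1/2$, and the density $f$ of $\nu$ satisfies
$m_j^f\le4$.

Both $\nu^{*4}$ and $u_{\Alt(\Omega)}$ have trivial and sign coefficients
equal to one. All other coefficients of $u_{\Alt(\Omega)}$ vanish. By
Cauchy--Schwarz, Plancherel, Lemma~\ref{lem:fourier} and (E2),
\[
 4\norm{\nu^{*4}-u_{\Alt(\Omega)}}_{\TV}^2
 \le\sum_{d_\lambda>1}d_\lambda\lVert\widehat f(\lambda)\rVert_{\HS}^8
 \le C\sum_{d_\lambda>1}d_\lambda^{-3/2}\le CM^{-3/2}.
\]
Replacing the four factors $\nu$ by $\mu$ costs at most $64\eta$.
\end{proof}

\section{Adaptive queries and choice of parameters}\label{sec:adaptive}

It remains to allow adaptive queries in both directions. We use two standard
devices: the passage from total variation to a pointwise lower bound
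\cite{AD}, and Patarin's comparison of transcript probabilities \cite{PH}.
See \cite{MPR} for the corresponding composition principle for ciphers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first choose a state space $\mathcal X$ and a block length $T$.

If $q\le7M/8$, put $K=\max\{q,100nN\}$ and $\mathcal X=\Omega_K$. Let $T$ be
the least even integer that is at least $C_1nK/N$. The group $\Alt(\Omega)$
acts transitively on $\mathcal X$.

If $q>7M/8$, put $K=7M/8$ and $\mathcal X=\Alt(\Omega)$. Let $T$ be four times
the least even integer that is at least $C_1nK/N$.

In both cases $T\le Cn(n+q/N)$. Let $P$ be the transition matrix of $\Psi_T$
on $\mathcal X$. It is doubly stochastic, and its transpose is the transition
matrix of $\Psi_T^{-1}$. Every row and every column of $P$ is within
$1/(4N)$ of uniform in total variation. In the first case this is
Corollary~\ref{cor:marked}. In the second it follows from that corollary and
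Proposition~\ref{prop:transfer} with $\eta=N^{-2}$, since inversion and
translation preserve the distance from uniform. Consequently, for all
$\mathbf x,\mathbf y\in\mathcal X$,
\[
 P^2(\mathbf x,\mathbf y)
 \ge\frac1{|\mathcal X|}\Bigl(\sum_{\mathbf z}
     \min\{P(\mathbf x,\mathbf z),P(\mathbf z,\mathbf y)\}\Bigr)^2
 \ge\frac{(1-1/(2N))^2}{|\mathcal X|}\ge\frac{1-1/N}{|\mathcal X|}.
\]
So $P^2=(1-1/N)J+(1/N)P'$, where $J$ has constant entries $1/|\mathcal X|$ and
$P'$ is doubly stochastic. It follows that $P^{2j}\ge(1-N^{-j})J$ entrywise.
Further rounds preserve this inequality, because they too are doubly
stochastic. Take $j=\lceil\log_2(1/\varepsilon)/n\rceil$. For $r\ge2jT$, every
transition of $\Psi_r$ on $\mathcal X$ has probability at least
$(1-\varepsilon)/|\mathcal X|$.

We may assume that the adversary is deterministic. Each of its possible
transcripts occurs exactly when the permutation takes prescribed values at
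certain points, at most $q$ in number. By summing the preceding bound, every
transcript has probability under $\Psi_r$ at least $1-\varepsilon$ times its
ideal probability. The two transcript laws are thus within $\varepsilon$ in
total variation. Finally,
\[
 2jT\le C(n+q/N)\bigl(n+\log_2(1/\varepsilon)\bigr),
\]
which proves \eqref{eq:main}.
\end{proof}

\section{Pitfalls, limitations, and the remaining gap}\label{sec:limits}

The argument in \cite{Jiang} starts from a pointwise upper bound on the
marked-card kernel. No comparable bound holds here after the number of rounds
that we use. Let $U\le G$ be a subspace, and mark the $q=|U|^2$ points of
$U\times U$. With probability $N^{-|U|r}$, all round functions vanish on $U$.
For even $r$, all the marked points are then fixed. This transition has
likelihood ratio at least
\[
 (M/e)^qN^{-r\sqrt q}
\]
relative to uniform, which is enormous unless $r\ge(2-o(1))\sqrt q$. For
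$q=N^{3/2}$, a two-sided pointwise estimate thus needs order $N^{3/4}$ rounds,
whereas Theorem~\ref{thm:main} needs $O(N^{1/2}\log N)$. This is why we control
the marked cards through entropy, and derive only a pointwise lower bound.

The factor $n$ between \eqref{eq:lower} and \eqref{eq:main} arises because the
clock must halve the entropy about $n$ times. Each halving moves a given card
a bounded number of times in the twin couplings, so the loss resembles the
coupon-collector logarithm for random transpositions. We expect that $O(q/N)$
rounds suffice for $q\ge N$, but we have not proved it. For $q\ll N$ the
earlier results use fewer rounds than ours.

The constants have not been optimized and give no guidance for practical
round counts. The proof treats addition in $\mathbb F_2^n$ and independent,
uniformly random round functions. We make no claim for modular addition or
for any concrete cipher.

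\appendix
\section*{Detailed analytic inputs}
\addcontentsline{toc}{section}{Detailed analytic inputs}
The appendices prove Proposition~\ref{prop:loss} and Lemma~\ref{lem:scalar}.
Assumption \eqref{eq:range} is in force throughout.

\section{Regular configurations}\label{app:regular}

The twin needs room to move. We show that three rounds provide it from any
start. Put
\[
 b=\min\{2K/N,\,15N/16\}.
\]
The definition of $h$ gives
\begin{equation}\label{eq:sparse}
 h\ge2\qquad\Longrightarrow\qquad b\rho\le1/8\quad\text{and}\quad b\le N/16 .
\end{equation}

\begin{definition}
A configuration is \emph{regular} if
\begin{enumerate}[label=(R\arabic*)]
\item every row and every column contains at most $b$ cards;
\item for any two distinct columns, at least $N/1024$ rows are vacant in both.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
If $t\ge3$ and round $t$ is a row round, then $X^{(t)}$ is regular with
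probability at least $1-N^{-40}$. The transposed statement holds for a column
round.
\end{lemma}
\begin{proof}
Condition on the configuration before a row round. The number of cards in a
given column after that round is a sum of $N$ independent Bernoulli variables,
with total mean $K/N\le7N/8$. By (E1), it exceeds $b$ with probability at most
\[
 e^{-K/(3N)}+e^{-N/128}\le2N^{-47}.
\]
The same holds for a given row after a column round. A row round does not
change the row counts. Except with probability $6N^{-46}$, therefore,
$X^{(t)}$ satisfies (R1) and every column of $X^{(t-2)}$ has at least $N/16$
vacant points.

Condition on an $X^{(t-2)}$ with the latter property, and fix a row $x$ and
$a\ne0$. After the column round $t-1$, consider the $N/2$ events that both
$(x,y)$ and $(x,y+a)$ are vacant, indexed by the pairs $\{y,y+a\}$. They are
independent, and each has probability at least $1/256$. By (E1), at least
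$N/1024$ of them occur, except with probability $e^{-cN}$.

Now condition on an $X^{(t-1)}$ for which this holds for all $x$ and $a$. Fix
columns $y$ and $y+a$. After round $t$, each row is vacant in both with
probability at least $1/512$, independently of the other rows. Another use of
(E1), followed by union bounds, proves (R2) outside an event of probability
$2N^2e^{-cN}$.
\end{proof}

\section{The twin and its conditional geometry}\label{app:twin}

Fix a column round $t\ge4$, with round function $g$. Write $X=X^{(t-1)}$ and
$Y=C_gX=X^{(t)}$. Independently of $(X,g)$, choose
\begin{itemize}
\item a uniform $a\in G\setminus\{0\}$;
\item independently, a uniform linear subspace $U\le G$ of size $h$, and then
a uniform coset $I$ of $U$.
\end{itemize}
Let $s$ be the row shift that adds $a$ to $y$ in the rows $x\in I$ and fixes
the other rows. Define
\[
 Y'=C_g\,sX=wY,\qquad w=C_g\,s\,C_g .
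\]
Let $\mathsf P$ be the law of $(a,U,Y,Y')$. Let $\mathsf P_*$ be its law when
$X$ is replaced by a uniform element of $\Omega_K$.

\begin{lemma}[Twin inequality]\label{lem:twin}
Under $\mathsf P$, the configurations $Y$ and $Y'$ have the same law, and
\begin{equation}\label{eq:twin}
 D(\mathsf P\Vert\mathsf P_*)\le\Ent_{t-1}.
\end{equation}
When $X$ is uniform, $Y$ is uniform and independent of $(a,U,w)$.
\end{lemma}
\begin{proof}
Round $t-1$ is a row round, so $sX$ has the law of $X$ for each fixed $s$.
This proves the first assertion. The laws $\mathsf P$ and $\mathsf P_*$ are
images of the law of $X$ and of the uniform law under the same Markov kernel,
which gives \eqref{eq:twin}. If $X$ is uniform, then $C_gX$ is uniform for
every value of $(g,a,U,I)$.
\end{proof}

A \emph{cell} is a set $(x+U)\times\{y\}$. Each column has $1/\rho$ cells, and
column shifts permute the cells. The columns are divided into the \emph{pairs}
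$\{y,y+a\}$. In such a pair, $w$ exchanges the cells
\begin{equation}\label{eq:cells}
 (I+g(y))\times\{y\}\qquad\text{and}\qquad(I+g(y+a))\times\{y+a\}
\end{equation}
by adding $g(y)+g(y+a)$ to the row coordinate. It fixes the other points of
the pair. Given $(a,U)$, the first cell and this offset are independent and
uniform, and they are independent across pairs.

Fix $i$, and call cards $1,\dots,i-1$ \emph{exposed}. The \emph{history} is
$\mathcal H_i=(a,U,Y_{<i},Y'_{<i})$. Let $F$ and $F'$ be the complements of
$Y_{<i}$ and $Y'_{<i}$ in $\Omega$.

\begin{definition}
A pair of columns is \emph{quiet} if $Y_j=Y'_j$ for every exposed card $j$ in
it. A point is \emph{open} if its pair is quiet, its cell contains no point of
$Y_{<i}$, and no column contains more than $b$ points of $Y_{<i}$. Let
$\mathcal A_i$ be the set of ordered pairs $(z,z')$ of open points whose
columns differ by $a$.
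\end{definition}

These notions depend only on $\mathcal H_i$. Since $w$ preserves each pair of
columns, every open point belongs to $F\cap F'$.

\begin{lemma}[Stationary conditional kernel]\label{lem:kernel}
Under $\mathsf P_*$, conditionally on $\mathcal H_i$, the probability of
$(Y_i,Y'_i)=(z,z')$ is $Q(z,z')/|F|$, where $Q$ is a doubly stochastic matrix
indexed by $F\times F'$. Moreover,
\begin{equation}\label{eq:Q}
 Q(z,z)\ge\frac12\quad(z\text{ open}),\qquad
 \frac\rho N\le Q(z,z')\le\frac{256\rho}N\quad((z,z')\in\mathcal A_i).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:twin}, $Y_i$ is conditionally uniform on $F$ and independent
of $w$. The conditional law of $w$ is its law given $(a,U)$ and the equations
$wY_j=Y'_j$ for $j<i$. Let $Q(z,z')$ be the conditional probability that
$wz=z'$. Every such $w$ maps $F$ bijectively onto $F'$, so $Q$ is doubly
stochastic.

The conditioning factors over the pairs of columns. Consider a quiet pair, and
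assume that all columns contain at most $b$ exposed cards. Let $k,k'$ be the
numbers of cells without exposed cards in its two columns. The conditioning
says exactly that both cells in \eqref{eq:cells} are of this kind. There are
$kk'h$ equally likely choices of the first cell and the offset. Hence, for
open $z$ in the first column and open $z'$ in the second,
\[
 Q(z,z')=\frac1{kk'h},\qquad Q(z,z)=1-\frac1k .
\]
Both $k$ and $k'$ lie between $1/\rho-b$ and $1/\rho$. The lower bound is at
least $1/(16\rho)$: use $b\le15N/16$ if $h=1$, and \eqref{eq:sparse}
otherwise. Since $1/(16\rho)\ge2$ and $\rho^2/h=\rho/N$, this proves
\eqref{eq:Q}.
\end{proof}

The next lemma concerns the actual process. Its probabilities average over
$(a,U,I)$ with $(X,g)$ fixed, so the configuration $Y$ is fixed as well.

\begin{lemma}[Quiet pairs are available]\label{lem:available}
Suppose that $X$ is regular. For every $i$ and all $z,z'\in F$ in distinct
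columns,
\begin{align}
 \Prb\bigl((z,z')\in\mathcal A_i\mid X,g\bigr)&\ge\frac1{1024N},
 \label{eq:available1}\\
 \Prb\bigl((Y_i,Y'_i)\in\mathcal A_i\mid X,g\bigr)&\ge\frac\rho{16}.
 \label{eq:available2}
\end{align}
\end{lemma}
\begin{proof}
The column counts of $Y$ equal those of $X$, so they are at most $b$. A pair
of columns is quiet exactly when no exposed card of $X$ lies in those columns
and in a row of $I$. A fixed row belongs to $I$ with probability $\rho$. A
fixed nonzero vector belongs to $U$ with probability
$(h-1)/(N-1)\le\rho$.

For \eqref{eq:available1}, the columns of $z,z'$ differ by $a$ with
probability $1/(N-1)$, independently of $(U,I)$. Condition on this event. If
$h=1$, the cells of $z,z'$ are single unoccupied points, and the pair is quiet
with probability at least $1/1024$ by (R2). Suppose that $h\ge2$. Each of the
two cells contains an exposed card with probability at most $b\rho$, and the
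pair fails to be quiet with probability at most $2b\rho$. These sum to at most
$1/2$, by \eqref{eq:sparse}.

For \eqref{eq:available2}, write $X_i=(x,y)$. Card $i$ differs from its twin
exactly when $x\in I$, which has probability $\rho$. Given this event, $U$ and
$a$ remain independent and uniform, and $I=x+U$. If the pair $\{y,y+a\}$ is
quiet, the two exchanged cells contain no exposed card, and then
$(Y_i,Y'_i)\in\mathcal A_i$. It suffices to bound the conditional probability
of quietness below by $1/16$.

If $h=1$, the pair is quiet whenever $(x,y+a)$ is vacant in $X$. By (R1) this
has probability at least $1/16$. If $h\ge2$, an exposed card occupies
$(x,y+a)$ with probability at most $b/(N-1)\le1/8$. Every other exposed card
in the two columns lies outside row $x$, and so lies in a row of $I$ with
probability at most $\rho$. The pair is therefore quiet with probability at
least $1-1/8-2b\rho\ge5/8$.
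\end{proof}

\section{The two entropy losses}\label{app:losses}

We keep the notation of Appendix~\ref{app:twin}; expectations refer to the
actual process unless stated otherwise. For a fixed $i$, let $p=p_i^{(t)}$ be
the conditional law of $Y_i$ given $Y_{<i}$. Let $p'$ be the conditional law
of $Y'_i$ given $Y'_{<i}$. Both are determined by $\mathcal H_i$, and $p$ is
also determined by $(X,g)$. Define
\begin{equation}\label{eq:S}
 S_i=\sum_{z\in F,\,z'\in F'}Q(z,z')\bigl(\sqrt{p(z)}-\sqrt{p'(z')}\bigr)^2 .
\end{equation}
For $z=(x,y)$, put
\[
 \theta_i(z)=\frac12\log^+\frac{Np(z)}{64\,(p^{\col}(y)+1/N)},
\]
and let
\begin{equation}\label{eq:T}
 T_i=\sum_{\substack{(z,z')\in\mathcal A_i\\ \theta_i(z)>0}}
      Q(z,z')\sqrt{p(z)p'(z')}\;e^{\theta_i(z)} .
\end{equation}

\begin{lemma}[Two test functions]\label{lem:tests}
Each of the following inequalities holds:
\begin{align}
 \Delta_t&\ge\frac12\sum_{i=1}^K\E S_i,\label{eq:first}\\
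 \Delta_t&\ge\sum_{i=1}^K\E\bigl[\theta_i(Y_i)\,
           \ind\{(Y_i,Y'_i)\in\mathcal A_i\}\bigr]-\sum_{i=1}^K\E T_i .
 \label{eq:second}
\end{align}
\end{lemma}
\begin{proof}
The pair $(a,U)$ has the same law under $\mathsf P$ and $\mathsf P_*$. By the
chain rule, $D(\mathsf P\Vert\mathsf P_*)$ is the sum over $i$ of the expected
relative entropy between the two conditional laws of $(Y_i,Y'_i)$ given
$\mathcal H_i$. Apply \eqref{eq:variational} to the $i$th term with
\[
 \varphi_i(z,z')=\tfrac12\log\bigl(|F|p(z)\bigr)
                +\tfrac12\log\bigl(|F|p'(z')\bigr).
\]
Both $Y$ and $Y'$ have the law of $X^{(t)}$. Hence \eqref{eq:chain} gives
$\sum_i\E\varphi_i(Y_i,Y'_i)=\Ent_t$. By Lemma~\ref{lem:kernel}, the
conditional mean of $e^{\varphi_i}$ under $\mathsf P_*$ is
\[
 \sum_{z,z'}Q(z,z')\sqrt{p(z)p'(z')}=1-\frac{S_i}2,
\]
because $Q$ is doubly stochastic. Together with \eqref{eq:twin}, this gives
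$\Ent_{t-1}\ge\Ent_t+\frac12\sum_i\E S_i$, which is \eqref{eq:first}.

For \eqref{eq:second}, repeat the argument with
$\varphi_i(z,z')+\theta_i(z)\ind\{(z,z')\in\mathcal A_i\}$. The conditional
mean of its exponential under $\mathsf P_*$ is at most
$1-S_i/2+T_i\le1+T_i$.
\end{proof}

\begin{lemma}[Evaluating the two losses]\label{lem:evaluate}
If $X$ is regular, then
\begin{equation}\label{eq:Slower}
 \E[S_i\mid X,g]\ge2^{-14}\rho\,V(p).
\end{equation}
For every $(X,g)$,
\begin{equation}\label{eq:Tupper}
 \E[T_i\mid X,g]\le640\rho\,V(p)+32\rho\,\E[S_i\mid X,g].
\end{equation}
\end{lemma}
\begin{proof}
Put $\delta(z)=\sqrt{p'(z)}-\sqrt{p(z)}$ for open $z$. By \eqref{eq:Q},
\begin{equation}\label{eq:Sparts}
 S_i\ge\frac12\sum_{z\text{ open}}\delta(z)^2
   +\frac\rho N\sum_{(z,z')\in\mathcal A_i}\bigl(\sqrt{p(z)}-\sqrt{p'(z')}\bigr)^2 .
\end{equation}
Write $d(z,z')=(\sqrt{p(z)}-\sqrt{p(z')})^2$. For $(z,z')\in\mathcal A_i$,
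\[
 d(z,z')\le2\bigl(\sqrt{p(z)}-\sqrt{p'(z')}\bigr)^2+2\delta(z')^2 .
\]
Each $z'$ is the second member of at most $N$ pairs in $\mathcal A_i$. Since
$\rho\le1/2$, it follows from \eqref{eq:Sparts} that
\[
 S_i\ge\frac{\rho}{2N}\sum_{(z,z')\in\mathcal A_i}d(z,z').
\]
Let $\Sigma_{\ne}$ and $\Sigma_=$ be the sums of $d(z,z')$ over ordered pairs
of points of $F$ in different columns and in the same column, respectively.
For regular $X$, \eqref{eq:available1} now gives
\[
 \E[S_i\mid X,g]\ge2^{-11}\rho\,\Sigma_{\ne}/M .
\]
For $z,z'$ in the same column, average the inequality
$d(z,z')\le2d(z,z'')+2d(z',z'')$ over the points $z''\in F$ outside that
column. There are at least $|F|-N$ of them. Summation gives
\[
 \Sigma_=\le\frac{4N}{|F|-N}\,\Sigma_{\ne}\le\Sigma_{\ne}.
\]
Since $\Sigma_=+\Sigma_{\ne}=2|F|V(p)$, we obtain $\Sigma_{\ne}\ge MV(p)/8$.
This proves \eqref{eq:Slower}.

For \eqref{eq:Tupper}, let $\beta_y$ be the $p$-mass of the points in column
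$y$ at which $\theta_i>0$. Such a point has $p(z)>64/M$, so $|F|p(z)\ge4$.
By \eqref{eq:tail},
\[
 \beta:=\sum_y\beta_y\le8V(p).
\]
At such a point we also have
\[
 \sqrt{p(z)}\,e^{\theta_i(z)}=\frac{\sqrt N\,p(z)}{8\sqrt{p^{\col}(y)+1/N}} .
\]
Let $\delta_y^2$ be the sum of $\delta(z)^2$ over the open points in column
$y$. By Cauchy--Schwarz, the sum of $\sqrt{p'(z')}$ over the open points in
column $y+a$ is at most
$\sqrt N\,\bigl(\sqrt{p^{\col}(y+a)}+\delta_{y+a}\bigr)$. The upper bound in
\eqref{eq:Q} therefore yields
\begin{equation}\label{eq:Tparts}
 T_i\le32\rho\sum_y\beta_y\,
   \frac{\sqrt{p^{\col}(y+a)}+\delta_{y+a}}{\sqrt{p^{\col}(y)+1/N}} .
\end{equation}
The variable $a$ is independent of $(X,g)$, so the conditional mean of
$\sqrt{p^{\col}(y+a)}$ is at most $(N-1)^{-1/2}$. The first part of the sum in
\eqref{eq:Tparts} thus has conditional mean at most $2\beta$. Since
$\beta_y\le p^{\col}(y)$, the second part is at most
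\[
 \sum_y\sqrt{\beta_y}\,\delta_{y+a}
 \le\frac\beta2+\frac12\sum_y\delta_y^2\le\frac\beta2+S_i,
\]
by \eqref{eq:Sparts}. Now use $\beta\le8V(p)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loss}]
By Lemma~\ref{lem:regular}, $X$ is regular except with probability $N^{-40}$.
Since $0\le V\le1$ and $K\le N^2$, \eqref{eq:first} and \eqref{eq:Slower} give
\begin{equation}\label{eq:Vsum}
 \rho\sum_i\E V(p_i^{(t)})\le2^{15}\Delta_t+N^{-38}.
\end{equation}
The value $\theta_i(Y_i)$ is a function of $Y$ and lies in $[0,\log N]$. Its
expectation is $\frac12\E\Lambda_{\col}(p_i^{(t)})$. Hence
\eqref{eq:available2} gives
\[
 \E\bigl[\theta_i(Y_i)\,\ind\{(Y_i,Y'_i)\in\mathcal A_i\}\bigr]
 \ge\frac\rho{32}\,\E\Lambda_{\col}(p_i^{(t)})-N^{-40}\log N .
\]
By \eqref{eq:Tupper}, \eqref{eq:first} and \eqref{eq:Vsum}, we have
$\sum_i\E T_i\le C(\Delta_t+N^{-38})$. Substitution in \eqref{eq:second} gives
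\[
 \rho\sum_i\E\Lambda_{\col}(p_i^{(t)})\le C\bigl(\Delta_t+N^{-37}\bigr).
\]
Together with \eqref{eq:Vsum}, this is \eqref{eq:loss}. For a row round,
transpose Appendices~\ref{app:twin} and~\ref{app:losses}.
\end{proof}

\section{Scalar inequalities}\label{app:scalar}

The splitting of relative entropy into a square-root term and a logarithmic
tail follows \cite{Jiang}. The comparison between rows and columns is the
additional step needed here.

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Put $f=|F|p$ and $V=V(p)$. Then
\begin{equation}\label{eq:hellinger}
 \E_{u_F}(\sqrt f-1)^2=2-2\sqrt{1-V}\le2V .
\end{equation}
For $v\ge4$ we have $v\le4(\sqrt v-1)^2$. This proves \eqref{eq:tail}.

Let $L=64\cdot65$. There is an absolute constant $C$ such that
\[
 v\log v-v+1\le C(\sqrt v-1)^2+v\log^+(v/L)\qquad(v\ge0).
\]
Indeed, on $[0,L]$ the ratio of the left side to $(\sqrt v-1)^2$ is bounded,
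since it tends to $2$ at $v=1$. For $v>L$, the left side minus $v\log(v/L)$
is at most $v\log L$, and $v\le4(\sqrt v-1)^2$. Take $v=f(z)\le Mp(z)$ and
average, using \eqref{eq:hellinger}. We obtain
\[
 D(p\Vert u_F)\le CV+\sum_zp(z)\log^+\bigl(Mp(z)/L\bigr).
\]
For $z=(x,y)$,
\[
 \frac{Mp(z)}L
 =\frac{Np(z)}{64\,(p^{\col}(y)+1/N)}\cdot\frac{Np^{\col}(y)+1}{65},
\]
and the last factor is at most $\max\{1,Np^{\col}(y)/64\}$. This proves
\eqref{eq:split}.

Call a column \emph{heavy} if its mass exceeds $64/N$. In any column, the
points with $f<4$ have total mass at most $4N/|F|\le32/N$. At least half the
mass of a heavy column therefore lies on $\{f\ge4\}$. By \eqref{eq:tail}, the
heavy columns have total mass at most $16V$.

If $p(x,y)>0$, the inequality $\log v\le v$ gives
\[
 \log\frac{Np^{\col}(y)}{64}
 \le\log^+\frac{Np(x,y)}{64\,(p^{\row}(x)+1/N)}
   +\frac{p^{\col}(y)\,(p^{\row}(x)+1/N)}{p(x,y)} .
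\]
Multiply by $p(x,y)$ and sum over such points in heavy columns. Since
$\sum_x(p^{\row}(x)+1/N)=2$, the result is
\[
 \Gamma_{\col}(p)\le\Lambda_{\row}(p)+2\sum_{y\text{ heavy}}p^{\col}(y)
 \le\Lambda_{\row}(p)+32V .
\]
This is \eqref{eq:cross}.
\end{proof}

\end{document}
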